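\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title{Uniqueness for the large-$N$ Makeenko--Migdal equation\\ on compact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the large-$N$ Makeenko--Migdal equation, together with positivity, determines the master field of two-dimensional Yang--Mills theory on every closed oriented surface. The continuous positive solutions form a one-parameter family, indexed by a flux, and the master field is the only real one. Solutions are also classified by their flux on the plane and, given arbitrary spectral data on the boundary, on the disk and on all oriented surfaces of positive genus. As an application, we obtain the large-$N$ limit of the $SU(N)$ theory on these compact surfaces, with arbitrary constraints on the boundary holonomies.
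\end{abstract}

\section{Introduction}

The Yang--Mills measure on a surface $\Sigma$, with structure group $U(N)$ or $SU(N)$, assigns a random unitary matrix $\hol(L)$ to each loop $L$. For loops in a graph, the law of these matrices is given by a product of heat kernels, one for each face, evaluated at a time equal to the area of the face \cite{Sen1,Sen2,LevyMarkov}. We use the metric $\langle X,Y\rangle=N\,\mathrm{trace}(X^*Y)$ and the normalized trace $\tr=\frac1N\mathrm{trace}$. I.~M. Singer \cite{Singer} conjectured that $\tr(\hol(L))$ then converges, as $N\to\infty$, to a deterministic quantity $W(L)$, called the \textit{master field}.

Makeenko and Migdal \cite{MM} proposed to find $W$ by solving a closed equation. Its two-dimensional form \cite{KK} is the following. Suppose $L$ has a simple crossing at $v$, which cuts it into two loops $L_1$ and $L_2$. Let $t_1,\dots,t_4$ be the areas of the faces around $v$ in cyclic order, starting with the face between the two outgoing strands. Then
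\begin{equation}\label{MM.eq}
\left(\frac{\partial}{\partial t_1}-\frac{\partial}{\partial t_2}+\frac{\partial}{\partial t_3}-\frac{\partial}{\partial t_4}\right)W(L)=W(L_1)W(L_2).
\end{equation}
The finite-$N$ version of \eqref{MM.eq} was proved for the plane by T.~L\'evy \cite{LevyMaster}. It was proved for compact surfaces, with or without constraints on the boundary holonomies, by Driver, Gabriel, Hall, and Kemp \cite{DGHK}.

Whether \eqref{MM.eq} \textit{determines} $W$ is another matter. In the plane, L\'evy characterizes the master field by \eqref{MM.eq} and an additional equation at the unbounded face. It was pointed out in \cite{DGHK} that a compact surface has no such face, so that \eqref{MM.eq} might fail to characterize the limit there. Later work has supplied the missing information from outside the equation. On the sphere, Dahlqvist and Norris \cite{DN} and Hall \cite{Hall} showed that \eqref{MM.eq} determines $W$ from its values on simple loops and their powers, and these values were computed in \cite{DN} from a discrete Coulomb gas. In positive genus, Dahlqvist and Lemoine \cite{DL1,DL2} used \eqref{MM.eq} to reduce the problem to a special class of loops, which they could treat on the torus. Dahlqvist \cite{Dahl} recently treated this class in higher genus, building on work of Magee \cite{Magee}. Thus the master field is known to exist on all closed oriented surfaces, but in each case its identification rests on an expansion in characters.

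The goal of the present paper is to show that no such input is needed, provided one remembers that $W$ is positive definite. As in \cite{DGHK}, a graph is \textbf{admissible} if it contains $\partial\Sigma$ and its faces are disks. (In the plane, we ask that the graph be connected, and we omit the area of the unbounded face.)

\begin{definition}\label{solution.def}
A \textbf{solution} on $\Sigma$ is a complex-valued function $W$ on loops with the following properties.
\begin{itemize}
\item[(P)] $W$ equals $1$ on constant loops and is unchanged by moving the base point or erasing backtracks. For loops $\ell_1,\dots,\ell_k$ with a common base point, the matrix $(W(\ell_i^{-1}\ell_j))$ is positive semidefinite.
\item[(C)] $W(L)\to1$, uniformly over simple loops $L$ bounding a disk, as the area of the disk tends to zero.
\item[(A)] For a loop traced out in an admissible graph, $W(L)$ depends only on the isotopy class of the configuration and on the areas of the faces.
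\item[(MM)] At each simple crossing in the interior of $\Sigma$, the directional derivative in \eqref{MM.eq} exists and \eqref{MM.eq} holds.
\end{itemize}
\end{definition}

\begin{theorem}[Classification of Solutions]\label{main.thm}
Let $\Sigma$ be the plane, or a compact, connected, oriented surface that has either positive genus or at most one boundary component. For each boundary component $\partial_j$, fix a probability measure $\mu_j$ on the unit circle.
\begin{enumerate}
\item For every solution $W$ there is a real number $\theta$, the \textbf{flux} of $W$, such that
\[
W(L)=1+\left(i\theta-\tfrac12\right)s+O(s^2)
\]
when $L$ is the positively oriented boundary of a disk of area $s$.
\item For every $\theta\in\mathbb R$, there is exactly one solution with flux $\theta$ such that $W(\partial_j^{\,n})=\int\zeta^n\,d\mu_j(\zeta)$ for all $j$ and $n$.
\end{enumerate}
In particular, on the plane and on every closed oriented surface, there is exactly one real-valued solution.
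\end{theorem}

The $U(N)$ master fields of \cite{LevyMaster,DN,DL2,Dahl} are real solutions, so Theorem \ref{main.thm} characterizes them. There is no restriction on the area. The theorem therefore covers both sides of the Douglas--Kazakov transition on the sphere, and it shows that the unbounded face condition in the plane is a consequence of positivity and reality. Neither (P) nor (C) can be dropped. In the plane, we may multiply the master field by the exponential of a real multiple of the signed area, which destroys only positivity. The function that vanishes on all nontrivial reduced loops satisfies everything except (C).

That positivity should select the physical solution of a loop equation is the premise of the numerical bootstrap of Anderson and Kruczenski \cite{AK} and Kazakov and Zheng \cite{KZ}. On the lattice, uniqueness at strong coupling was proved by Chatterjee \cite{Chatterjee}. Theorem \ref{main.thm} confirms the premise for a continuum gauge theory at all couplings. It also allows us to prove convergence by compactness, as follows.

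\begin{theorem}[Large-$N$ Limit with Constraints]\label{limit.thm}
Let $\Sigma$ be a compact surface as in Theorem \ref{main.thm}. Consider the $SU(N)$ Yang--Mills measure on $\Sigma$, with the holonomy around each $\partial_j$ constrained to a conjugacy class whose empirical eigenvalue distribution converges weakly to $\mu_j$. Then for every loop $L$, $\tr(\hol(L))$ converges in probability to $W(L)$, where $W$ is the solution with flux zero and boundary data $(\mu_j)$.
\end{theorem}

For closed surfaces, this gives a proof of the existence of the master field that is the same in outline for every genus and uses no representation theory. To our knowledge, the case of general constraints has not appeared in the literature. We do not treat nonorientable surfaces, or surfaces of genus zero with two or more boundary components.

The proof of uniqueness has three steps. In Section \ref{drift.sec}, we show that the holonomy around a small loop has a square-integrable drift. Differences of drifts are conjugate variables in the sense of Voiculescu \cite{Voi5,Voi6}, and the estimate is inspired by Dabrowski's use of such variables to rule out central sequences \cite{Dab}. In Section \ref{simple.sec}, we show that every solution has a Markov property across simple closed curves, and that the spectrum of a moving curve obeys the Euler equation that Matytsin \cite{Mat} and Guionnet \cite{Gui} obtained for spherical integrals. In Section \ref{unique.sec}, convexity identifies these spectra, and the remaining loops are found recursively. Section \ref{limit.sec} treats the large-$N$ limit and existence.

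\section{Solutions on surfaces}

\subsection{Conventions}

We present $\Sigma$ as a union of Euclidean triangles and take all paths to be polygonal, so that any finite set of paths can be traced out in a graph. Since only isotopy classes and areas matter, nothing is lost by doing so. In an isotopy of graphs, the vertices of the polygons move piecewise analytically. Any such motion of the face areas that keeps them positive and preserves their sum can be realized by an isotopy. Also, isotopic graphs with the same face areas are joined by an isotopy along which the areas are constant: as in Moser's lemma, one corrects a given isotopy by transferring area between adjacent faces. Through Section \ref{unique.sec}, graphs lie in the interior of $\Sigma$ and need not be admissible, unless we say otherwise.

Suppose $W$ satisfies (P). The GNS construction represents the loops based at a point $v$ as unitaries generating a von Neumann algebra, with a faithful normal trace $\tau$ extending $W$. Concatenation becomes multiplication, and conjugation by a path identifies the algebras at its two endpoints. We write $\|\cdot\|$ for the operator norm and $\|X\|_2=\tau(X^*X)^{1/2}$. If $v$ is a vertex of $\G$, then $M(\G,v)$ denotes the subalgebra generated by the loops in $\G$ based at $v$, and $E_\G$ denotes the conditional expectation onto it.

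Let $\omega(s)$ be the supremum of $\|L-1\|_2$ over simple loops bounding a disk of area at most $s$. Condition (C) says that $\omega(s)\to0$. Pushing a loop across $k$ disks of area at most $s$ multiplies it by $k$ conjugates of such simple loops, and so moves it by at most $k\omega(s)$ in $L^2$. We may therefore separate parallel strands, open up a point where a curve touches itself, or push a curve off the boundary, at arbitrarily small cost. We call these \textbf{thin perturbations}, and we pass identities to the limit along them without comment. For the same reason, a solution is a continuous function of the areas.

\subsection{A local form of the equation}

For Section \ref{limit.sec}, it will be useful to work under a hypothesis that involves only deformations inside a disk. At a simple crossing $v$, let $\nu_v$ be the direction of differentiation in \eqref{MM.eq}, regarded as a vector of face areas.

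\begin{definition}\label{local.def}
A \textbf{local solution} is a function $W$ satisfying (P), (C), and the following condition. Let $U$ be a closed disk and let $\G^r$, $0\le r\le1$, be an isotopy of connected graphs that is constant outside $U$, with $\G^r\cap U$ connected and containing $\partial U$. Let $L^r$ be a loop carried by the isotopy. Suppose the vector of areas of the faces in $U$ has derivative $\sum_v\lambda_v\nu_v$, where the $\lambda_v$ are constants and $v$ ranges over simple crossings of the loop inside $U$. Then
\begin{equation}\label{local.eq}
W(L^1)-W(L^0)=\int_0^1\sum_v\lambda_vW(L^r_{v,1})W(L^r_{v,2})\,dr,
\end{equation}
where $L^r_{v,1}$ and $L^r_{v,2}$ are the two pieces of $L^r$ cut at $v$.
\end{definition}

Every solution is a local solution. Indeed, the derivatives in the directions $\nu_v$ are continuous by \eqref{MM.eq}, so $W(L)$ is continuously differentiable along their span. From now until the end of Section \ref{unique.sec}, $W$ denotes a local solution.

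\section{The drift of a solution}\label{drift.sec}

\subsection{Moving a petal}

A \textbf{corner} of $\G$ at $v$ is a sector between two consecutive edges at $v$. A \textbf{petal} in a corner $\kappa$ is a simple loop based at $v$, leaving and returning in $\kappa$, that positively bounds a disk meeting $\G$ only at $v$. Its area is the area of this disk. Petals are \textbf{disjoint} if their disks meet only at $v$. The product of two adjacent petals, taken in counterclockwise order, is a thin perturbation of a single petal.

\begin{lemma}\label{petal.lem}
\begin{enumerate}
\item[(a)] The joint distribution of $M(\G,v)$ and a family of disjoint petals in $\kappa$, listed counterclockwise, depends only on the areas of the petals.
\item[(b)] Let $e$ be an edge from $v$ to $v'$, and let $\kappa$ and $\kappa'$ be the corners at its two ends on one side of $e$. If $y'$ is a petal in $\kappa'$, then $ey'e^{-1}$ has the same joint distribution with $M(\G,v)$ as a petal of the same area in $\kappa$.
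\item[(c)] Let $e$ be an outgoing edge at $v$. Let $y_r$ and $y_r'$, $0<r\le s$, be nested families of petals of area $r$ in the corners to the right and to the left of $e$, respectively, with $y_s$ and $y'_s$ disjoint. Then for any loop $w$ in $\G$ based at $v$,
\begin{multline}\label{cross.eq}
\tau(y_sw)-\tau(y'_sw)=\int_0^s\Big(\sum_{w=w_1ew_2}\tau(y'_rw_1)\,\tau(ew_2y_{s-r})\\
-\sum_{w=w_1e^{-1}w_2}\tau(y'_rw_1e^{-1})\,\tau(w_2y_{s-r})\Big)dr.
\end{multline}
\end{enumerate}
\end{lemma}

\begin{proof}
Two families as in (a) are isotopic, because both can be shrunk into a small neighborhood of $v$. We choose the isotopy to keep the areas constant. Over a short parameter interval, the petals stay inside a fixed disk, and \eqref{local.eq} applies with all $\lambda_v=0$. Part (b) follows because $ey'e^{-1}$ is a thin perturbation of a petal in $\kappa$.

For (c), consider the loop $y_{s-r}y'_rw$. Perturb it so that it passes from the first petal to the second along a short arc that crosses $e$ from right to left, away from $v$. Near this arc, separate the $m$ passages of $w$ along $e$ into parallel strands, numbered from right to left. We obtain $m$ simple crossings. Let $I_0,\dots,I_m$ be the faces along the arc on the side toward $v$, and $O_0,\dots,O_m$ those on the other side. Thus $I_0$ and $I_m$ are the interiors of the two petals.

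Put $\varepsilon_j=1$ if the $j$th strand is outgoing and $\varepsilon_j=-1$ otherwise. The vector at the $j$th crossing is
\[
\nu_j=\varepsilon_j\,(I_{j-1}-O_{j-1}-I_j+O_j).
\]
As $r$ increases, the areas change at the rate $-I_0+O_0+I_m-O_m=-\sum_j\varepsilon_j\nu_j$. Cutting at the $j$th crossing gives the two loops in the corresponding term of \eqref{cross.eq}, so the claim follows from \eqref{local.eq}.
\end{proof}

By (a) and (b), the trace of a petal of area $s$ is a function $\varphi(s)$ of the area alone. Let $y$ and $\hat y$ be disjoint petals of area $s$. Apply (c) to the graph consisting of $y$, with $e=y$ and $w=y^{-1}$, letting the left-hand petals fill up the interior of $y$. We find that
\begin{equation}\label{psi.eq}
\psi(s):=\tau(\hat yy^{-1})=1-\int_0^s|\varphi(r)|^2\,dr.
\end{equation}
The same device separates repeated occurrences of a petal in any word.

\begin{lemma}\label{separate.lem}
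Let $y$ be a petal of small area $s$ in $\kappa$, and let $y_1,\dots,y_k$ be disjoint petals of area $s$ in $\kappa$, listed counterclockwise. Let $\varepsilon_i=\pm1$, $X_i\in M(\G,v)$, and $Y\in L^2(M(\G,v))$. Then
\begin{equation}\label{separate.eq}
\tau(Yy^{\varepsilon_1}X_1\cdots X_{k-1}y^{\varepsilon_k})=\tau(Yy_1^{\varepsilon_1}X_1\cdots X_{k-1}y_k^{\varepsilon_k})-sS+R,
\end{equation}
where $|R|\le C_k\,s\,\omega(s)\|Y\|_2\prod_i\|X_i\|$ and
\[
S=\sum_{i<j}\varepsilon_i\varepsilon_j\,\tau(X_i\cdots X_{j-1})\,\tau(YX_1\cdots X_{i-1}X_j\cdots X_{k-1}).
\]
\end{lemma}

\begin{proof}
We may take $y=y_k$. Suppose first that $Y$ and the $X_i$ are loops. We replace the occurrences of $y$ by $y_1,y_2,\dots$ one at a time. If $\varepsilon_i=1$, apply \eqref{cross.eq} in the graph $\G\cup y_1\cup\dots\cup y_{i-1}\cup y$, with $e=y$, with right-hand petals filling up $y_i$, and with left-hand petals filling up $y$. Each remaining occurrence $j>i$ contributes an integral over $[0,s]$ of a product of two traces, with sign $-\varepsilon_j$. If $\varepsilon_i=-1$, take adjoints first, which gives the sign $+\varepsilon_j$.

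The resulting exact identity is multilinear and separately normal in $Y$ and the $X_i$, so it extends to the stated generality. Replacing all petals in the integrands by $1$ gives $-sS$, with the stated error.
\end{proof}

\subsection{An a priori estimate}

We have assumed no regularity beyond (C). The next result is the source of all further regularity. The idea is that a petal can be carried past other petals on either side, while averaging over these choices contracts the $L^2$ norm.

\begin{proposition}\label{apriori.prop}
Let $\kappa$ be a corner in a face of area greater than $3t$. For $s\le t$, let $A_s$ be the average of $\lfloor t/s\rfloor$ disjoint petals of area $s$ in $\kappa$. Then $\|A_s-\varphi(s)\|_2\le Cs$, where $C$ depends only on $W$ and $t$.
\end{proposition}

\begin{proof}
Put $\gamma=\psi(s)-|\varphi(s)|^2$. If $A$ is the average of $n$ disjoint petals of area $s$, minus $\varphi(s)$, then
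\begin{equation}\label{average.eq}
\|A\|_2^2=\gamma+\frac{1-\psi(s)}n\le\gamma+\frac sn .
\end{equation}
It therefore suffices to show that $\gamma\le Cs^2$ for small $s$.

Let $z$ and $z'$ be disjoint petals of area $\delta$ in a corner of some graph, and let $Y$ and $Z$ belong to the algebra of that graph. We apply Lemma \ref{separate.lem} with $k=2$, starting from either occurrence of the petal. It shows that both $\tau(YzZz^*)$ and $\tau(Yz'Zz'^*)$ exceed each of $\tau(YzZz'^*)$ and $\tau(Yz'Zz^*)$ by $\delta\tau(Y)\tau(Z)+O(\delta\omega(\delta))$. With $d=z-z'$, we obtain
\[
\tau(YdZd^*)=2\delta\,\tau(Y)\tau(Z)+O(\delta\omega(\delta)).
\]
Now suppose $X$ is in the algebra of the graph, with $\tau(X)=0$ and $\|X\|\le2$. Expanding the commutator gives $\|[X,d]\|_2^2=4\delta\|X\|_2^2+O(\delta\omega(\delta))$. Since $\|[X,z]\|_2=\|[X,z']\|_2$, we conclude that
\begin{equation}\label{contract.eq}
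\left\|\tfrac12(X+zXz^*)\right\|_2^2=\|X\|_2^2-\tfrac14\|[X,z]\|_2^2\le\left(1-\tfrac\delta4\right)\|X\|_2^2+C\delta\omega(\delta),
\end{equation}
with an absolute constant $C$.

Let $t_0$ be one fifth of the area of $\Sigma$ (or $1$, in the plane), and let $n=\lfloor t_0/s\rfloor$. At a single point, choose disjoint petals in the following counterclockwise order: $n$ petals of area $s$, then petals $z_m,\dots,z_1$ of area $\delta=t_0/m$, then $n$ more petals of area $s$. Let $A$ and $B$ be the averages of the first and last groups, minus $\varphi(s)$. Define $X_0=B$ and $X_j=\frac12(X_{j-1}+z_jX_{j-1}z_j^*)$. By \eqref{contract.eq},
\[
\|X_m\|_2^2\le e^{-t_0/4}\|B\|_2^2+Ct_0\,\omega(\delta).
\]

On the other hand, $X_m$ is an average of elements $cBc^{-1}$, where $c$ is a subword of $z_m\cdots z_1$. If $y$ is a petal from the last group, then $cyc^{-1}$ is a thin perturbation of a petal of area $s$ disjoint from the first group: we slide $y$ around the outside of each $z_j$ occurring in $c$, as in Lemma \ref{petal.lem}(b). By \eqref{psi.eq}, therefore, $\tau(A^*X_m)=\gamma$. Letting $m\to\infty$ and using $\|A\|_2=\|B\|_2$, we get
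\[
\gamma\le e^{-t_0/8}\|A\|_2^2\le e^{-t_0/8}(\gamma+s/n).
\]
Hence $\gamma\le Cs/n\le C's^2$.
\end{proof}

\begin{proposition}[It\^o Formula]\label{ito.prop}
There is a real number $\theta$ such that $\varphi(s)=1+(i\theta-\frac12)s+O(s^2)$. If $y$ is a petal of area $s$ in $\kappa$, then $(E_\G y-1)/s$ converges weakly in $L^2$, as $s\to0$, to an element
\[
K_\kappa=i\Phi_\kappa-\tfrac12,\qquad\Phi_\kappa=\Phi_\kappa^*,\qquad\tau(\Phi_\kappa)=\theta.
\]
Furthermore, let $d_i=y^{\varepsilon_i}-1$, and let $Y$ and $X_i$ be as in Lemma \ref{separate.lem}. Then, as $s\to0$,
\begin{equation}\label{ito.eq}
\frac1s\,\tau(Yd_1X_1d_2\cdots X_{k-1}d_k)\longrightarrow
\begin{cases}
\tau\big(Y(i\varepsilon_1\Phi_\kappa-\frac12)\big),&k=1,\\
-\varepsilon_1\varepsilon_2\,\tau(Y)\tau(X_1),&k=2,\\
0,&k\ge3.
\end{cases}
\end{equation}
For small $s$, the left side is at most $C\|Y\|_2\prod\|X_i\|$ in absolute value, where $C$ depends only on $W$, $k$, and a lower bound for the area of the face.
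\end{proposition}

\begin{proof}
Suppose a continuous function $f$, with values in a Banach space, satisfies
\[
\|f(s+r)-f(s)-f(r)\|\le Csr
\]
for small $s,r>0$. Cutting commensurable $s$ and $s'$ into equal parts gives $\|f(s)/s-f(s')/s'\|\le C(s+s')$. It follows that $f(s)=\lambda s+O(s^2)$ for some $\lambda$.

Write $m(s)=E_\G y=E_\G A_s$. If the petals in $A_s$ precede those in $A_r$, then $m(s+r)=E_\G(A_sA_r)$. Taking traces and using Proposition \ref{apriori.prop}, we find that $|\varphi(s+r)-\varphi(s)\varphi(r)|\le Csr$. The preceding remark, applied to $\log\varphi$, gives $\varphi(s)=1+\lambda s+O(s^2)$. Consequently $\|A_s-1\|_2\le Cs$, and the remark applies to $m(s)-1$ in the norm of $L^1$. Thus $(m(s)-1)/s$ converges in $L^1$. Being bounded in $L^2$, it converges weakly there, to a limit $K_\kappa$.

Now let $k\ge2$. We expand the product of the $d_i$ and apply \eqref{separate.eq} to each term. The contributions of $S$ add up to $-s\varepsilon_1\varepsilon_2\tau(Y)\tau(X_1)$ if $k=2$, and they cancel if $k\ge3$. Up to the error $R$, what remains is the original expression with $k$ disjoint petals in place of $y$. In it, we may replace $d_k$ by its conditional expectation given $\G$ and the other petals, which is $O(s)$ in $L^2$. The expression is therefore $O(s\|Y\|_2)$, and it is $O(s\omega(s)\|Y\|)$ when $Y$ is bounded. By density it is $o(s)$ for every $Y\in L^2$.

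Finally, applying these rules to $(y-1)(y^{-1}-1)=2-y-y^{-1}$ gives $K_\kappa+K_\kappa^*=-1$. Since $\tau(K_\kappa)=\lambda$, the proof is complete.
\end{proof}

This proves Part 1 of Theorem \ref{main.thm}. We call $K_\kappa$ the \textbf{drift} at $\kappa$. The drift for a subgraph is the conditional expectation of the drift for the larger graph. In the situation of Lemma \ref{petal.lem}(b), we have
\begin{equation}\label{slide.eq}
K_\kappa=eK_{\kappa'}e^{-1}.
\end{equation}
If instead $\kappa$ and $\kappa'$ are the corners to the right and left of an outgoing edge $e$, then \eqref{cross.eq} gives
\begin{equation}\label{SD.eq}
\tau\big((K_\kappa-K_{\kappa'})w\big)=\sum_{w=w_1ew_2}\tau(w_1)\tau(ew_2)-\sum_{w=w_1e^{-1}w_2}\tau(w_1e^{-1})\tau(w_2).
\end{equation}

\section{Simple closed curves}\label{simple.sec}

Let $a$ be a simple loop based at $v$. We write its spectral measure $\mu$ in terms of the angle $x\in\mathbb R/2\pi\mathbb Z$, and we identify the algebra of $a$ with $L^\infty(\mu)$. The graph consisting of $a$ has a left and a right corner, which give real functions $\Phi_L,\Phi_R\in L^2(\mu)$. Put
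\[
u=\tfrac12(\Phi_R+\Phi_L),\qquad h=\tfrac12(\Phi_R-\Phi_L).
\]
For $f\in L^1(\mu)$ and $|z|<1$, define
\[
\mathcal C[f](z)=\tfrac12\tau(f)+\sum_{n\ge1}\tau(fa^n)z^n,\qquad H=\mathcal C[1].
\]
If $f$ is real, $\re\mathcal C[f]$ is a Poisson integral of $f\,d\mu$. By \eqref{SD.eq}, $2i\tau(ha^n)=\sum_{k=0}^{n-1}\tau(a^k)\tau(a^{n-k})$, which says that
\begin{equation}\label{H.eq}
2i\,\mathcal C[h]=H^2-\tfrac14 .
\end{equation}
The following consequence is a familiar property of free Fisher information \cite{Voi5,Voi6}.

\begin{lemma}\label{L3.lem}
The measure $\mu$ has a density $\rho$ with $\int\rho^3\,dx\le C(1+\|h\|_2^2)$. The function $H$ lies in the Hardy space of exponent $3$, and its boundary value at $z=e^{-ix}$ is $\pi\rho+ih$ for $\mu$-almost every $x$.
\end{lemma}

\begin{proof}
By \eqref{H.eq}, $\re\mathcal C[h]=\re H\,\im H$. The Cauchy--Schwarz inequality then gives $(\im H)^2\re H\le\re\mathcal C[h^2]$. The mean of $\re(H^3)$ over a circle $|z|=r$ is $1/8$, so the mean of $(\re H)^3$ is at most $\frac18+\frac32\|h\|_2^2$. This gives the density, and the theorem of M.~Riesz gives the Hardy space bound. The boundary value of $\re\mathcal C[f]$ is $\pi f\rho$, and the last claim follows from the first identity.
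\end{proof}

\subsection{A Markov property}

An \textbf{excursion} from $a$ is a loop at $v$ of the form $pxp'$, where $p$ and $p'$ run along $a$ and the path $x$ meets $a$ only at its endpoints. It leaves $a$ on one of the two sides and returns from one of the two sides. Let $E_a$ denote conditional expectation onto the algebra of $a$.

\begin{proposition}[Markov Property]\label{markov.prop}
Let $x_1,\dots,x_k$ be excursions from $a$, and put $x_0=x_k$. Define
\[
\varepsilon_j=\mathbf 1\{x_{j+1}\text{ leaves to the left}\}-\mathbf 1\{x_j\text{ returns from the left}\}.
\]
Then
\begin{equation}\label{markov.eq}
\sum_{j=0}^{k-1}\varepsilon_j\,E_a(x_1\cdots x_j)\,E_a(x_{j+1}\cdots x_k)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $w=x_1\cdots x_k$, and take a graph containing $a$ and $w$. Let $K$ be the drift in the corner at $v$ just to the left of the first edge of $a$. We move this corner once around the left side of $a$, using \eqref{slide.eq} along the edges of $a$ and \eqref{SD.eq} for each edge attached on the left. The result is
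\[
\tau\big((aKa^{-1}-K)w\big)=\sum\pm\,\tau(x_1\cdots x_ja^{l})\,\tau(a^{-l}x_{j+1}\cdots x_k).
\]
Here there is a term with sign $+$ whenever $x_{j+1}$ leaves to the left, and a term with sign $-$ whenever $x_j$ returns from the left. The integer $l$ depends on the term.

Replace $w$ by $a^nwa^{-n}$, which replaces each $l$ by $l+n$, and sum over $-m<n\le m$. The left side telescopes to
\[
\tau\big((a^mKa^{-m}-a^{-m}Ka^m)w\big).
\]
Since $K\in L^2$, the Ces\`aro means of this sequence tend to zero, by the mean ergodic theorem. Since $\rho\in L^2$, Parseval's formula shows that the right side converges to
\[
2\pi\int\sum_{j=0}^{k-1}\varepsilon_j\,E_a(x_1\cdots x_j)\,E_a(x_{j+1}\cdots x_k)\,\rho^2\,dx .
\]
This integral therefore vanishes. Replacing $x_1$ by $a^px_1$ multiplies the integrand by $e^{ipx}$, so the integrand vanishes as well.
\end{proof}

In particular, suppose $y$ leaves and returns on one side of $a$, while $w$ is a product of excursions that all leave and return on the other side. Then $E_a(yw)=E_a(y)E_a(w)$. Taking $y$ to be a small petal, we obtain
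\begin{equation}\label{oneside.eq}
\lim_{s\to0}\frac1s\,\tau\big((y-1)w\big)=\tau\big((i\Phi-\tfrac12)w\big),
\end{equation}
where $\Phi$ is the function $\Phi_L$ or $\Phi_R$ of $a$, according to the side containing $y$.

\subsection{The Euler equation}

A \textbf{sweep} is a family of simple loops $a_t$, indexed by an open interval, that are based at a common point and otherwise disjoint, such that $a_{t+s}$ lies to the right of $a_t$ and the two bound a crescent of area $s$. The loop $a_t^{-1}a_{t+s}$ is then a thin perturbation of a petal in the right corner of $a_t$. All the objects attached above to $a$ now depend on $t$. We write
\[
\D(f)=\iint\frac{|f(x)-f(x')|^2}{|e^{ix}-e^{ix'}|^2}\,d\mu(x)\,d\mu(x').
\]

\begin{proposition}[Euler Equation]\label{euler.prop}
Along a sweep, $\int(\rho u^2+\rho^3)\,dx$ is locally bounded in $t$, and $\D(u)$ is locally integrable in $t$. The Fourier coefficients of $\rho$ and $\rho u$ are continuous in $t$, and, in the sense of distributions,
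\begin{equation}\label{euler.eq}
\partial_t\rho+\partial_x(\rho u)=0,\qquad
\partial_t(\rho u)+\partial_x\Big(\rho u^2-\frac{\pi^2}3\rho^3\Big)=0 .
\end{equation}
\end{proposition}

\begin{proof}
The first bound follows from Proposition \ref{ito.prop} and Lemma \ref{L3.lem}. Fix $t$, and write $a=a_t$ and $b=a_{t+s}=ay$. A petal to the left of $a$ is also to the left of $b$, so \eqref{oneside.eq} with $w=b^n$ gives
\begin{equation}\label{martingale.eq}
\Phi_L(t+s)=E_b\,\Phi_L(t).
\end{equation}

For $f\in L^2(\mu_t)$ and $n\ge1$, the It\^o formula gives
\[
\frac{d}{ds}\Big|_{s=0^+}\tau(fb^n)=n\,\tau\big(f(i\Phi_R-\tfrac12)a^n\big)-\sum_{k=1}^{n-1}(n-k)\,\tau(a^k)\,\tau(fa^{n-k}).
\]
With $D=z\,\partial_z$, this is the coefficient of $z^n$ in $iD\mathcal C[f\Phi_R]-H\,D\mathcal C[f]$. We take $f=1$ and $f=\Phi_L$, using \eqref{martingale.eq} in the second case. The coefficients of $H$ and $\mathcal C[\Phi_L]$ are locally Lipschitz in $t$, by the bound in Proposition \ref{ito.prop}, so they are the integrals of their right derivatives. Since \eqref{H.eq} gives $iD\mathcal C[h]=H\,DH$, we find
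\[
\partial_tH=iD\mathcal C[u],\qquad
\partial_t\mathcal C[u-h]=iD\mathcal C[u^2-h^2]-H\,D\mathcal C[u-h].
\]
By \eqref{H.eq} and the first equation, $\partial_t\mathcal C[h]=H\,D\mathcal C[u]$. Adding this to the second equation gives
\[
\partial_t\mathcal C[u]=iD\big(\mathcal C[u^2-h^2]-\tfrac13H^3\big).
\]
On the circle $z=e^{-ix}$, we have $iD=-\partial_x$ and $\frac13\re(H^3)=\frac13\pi^3\rho^3-\pi\rho h^2$. Taking real parts of boundary values yields \eqref{euler.eq}.

It remains to estimate $\D(u)$. Let $\beta=\Phi_L(t)$ and $n(t)=\|\beta\|_2^2$. For a Laurent polynomial $p(\zeta,\xi)=\sum c_{kl}\zeta^k\xi^l$, put
\[
P=\sum c_{kl}\,b^k(y-1)b^l,\qquad Z=[b,P].
\]
Since $E_bZ=0$, \eqref{martingale.eq} implies
\[
n(t)-n(t+s)=\|\beta-E_b\beta\|_2^2\ge2\re\tau(\beta Z)-\|Z\|_2^2 .
\]
Now $\tau(\beta Z)=\tau(a[\beta,y-1]P)$. In this expression and in $\|Z\|_2^2$, every term contains at least two factors $y^{\pm1}-1$. By \eqref{ito.eq}, we may replace $b$ by $a$ up to an error $o(s)$, and, writing $\zeta=e^{ix}$ and $\xi=e^{ix'}$, we obtain
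\[
\frac{\tau(\beta Z)}s\to\iint p\,\xi\,\big(\beta(x)-\beta(x')\big)\,d\mu\,d\mu,\qquad
\frac{\|Z\|_2^2}s\to\iint|p|^2|\zeta-\xi|^2\,d\mu\,d\mu .
\]
Optimizing over $p$ shows that $\liminf_{s\to0}(n(t)-n(t+s))/s\ge\D(\beta)$. As $n$ is nonincreasing, $\D(\Phi_L)$ is locally integrable. The same argument for the sweep $a_{-t}^{-1}$ applies to $\Phi_R$, and the claim for $u$ follows.
\end{proof}

\subsection{Convexity}

Let $\mu$ be a probability measure on the circle. A \textbf{quantile function} of $\mu$ is a nondecreasing function $q$ on $\mathbb R$, with $q(\alpha+1)=q(\alpha)+2\pi$, that carries Lebesgue measure on $[0,1]$ to $\mu$ modulo $2\pi$. It is unique almost everywhere up to translation of $\alpha$, and is therefore determined by $\mu$ and the mean $\int_0^1q\,d\alpha$. By Helly's theorem, it depends continuously in $L^2[0,1]$ on these data.

Along a sweep, the first equation in \eqref{euler.eq} provides a function $\Lambda(t,x)$, $x\in\mathbb R$, with $\partial_x\Lambda=\rho$ and $\partial_t\Lambda=-\rho u$. Its inverse in $x$ is a quantile function $q(t,\alpha)$. For a test function $g$ with primitive $G$, we have $\int gq\,d\alpha=\int x\,\partial_xG(\Lambda)\,dx$. Differentiating in $t$ shows that
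\[
\dot q(t,\alpha)=u(t,q(t,\alpha)),
\]
where the dot denotes the distributional $t$-derivative. The mean of $q$ thus has derivative $\tau(u)=\theta$. We fix the additive constant in $\Lambda$ so that the mean equals $\theta t$.

The action associated with \eqref{euler.eq} is convex in $q$, which is an instance of McCann's displacement convexity \cite{McCann}; see also \cite{Gui}. We do not know in advance that our weak solutions minimize the action. The bound on $\D(u)$ makes up for this, through a commutator estimate in the manner of DiPerna and Lions \cite{DiPL}.

\begin{proposition}\label{convex.prop}
Let $(\rho,u)$ and $(\tilde\rho,\tilde u)$ have the properties listed in Proposition \ref{euler.prop} on the same time interval, with quantile functions $q$ and $\tilde q$. Then $d(t)=\int_0^1(q-\tilde q)^2\,d\alpha$ satisfies
\[
d''\ge2\int_0^1(\dot q-\dot{\tilde q})^2\,d\alpha
\]
in the sense of distributions. In particular, $d$ is convex.
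\end{proposition}

\begin{proof}
Let $\eta_\epsilon$ be a standard mollifier in $x$, supported in $[-\epsilon,\epsilon]$, and put $\Lambda^\epsilon=\Lambda*\eta_\epsilon$. Then
\[
R_\epsilon:=\partial_t\Lambda^\epsilon+u\,\partial_x\Lambda^\epsilon=\int\eta_\epsilon(x-x')\big(u(x)-u(x')\big)\rho(x')\,dx'.
\]
The function $x\eta_\epsilon(x)$ is bounded uniformly in $\epsilon$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{commutator.eq}
\int R_\epsilon^2\,\rho\,dx\le C\,\D(u)\sup_x\mu([x-\epsilon,x+\epsilon])\le C\epsilon^{2/3}\|\rho\|_{L^3}\,\D(u).
\end{equation}

Let $Q(t,\alpha)$ be a mollification of $\tilde q$ in both variables, and let $\chi(t)\ge0$ be a test function. The function $\chi(t)\big(x-Q(t,\Lambda^\epsilon)\big)$ is Lipschitz and periodic in $x$, so we may use it to test the second equation in \eqref{euler.eq}. With $Q$ and its derivatives evaluated at $(t,\Lambda^\epsilon)$, this gives
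\[
\iint\rho u\big[\chi'(x-Q)+\chi(u-\dot Q-Q_\alpha R_\epsilon)\big]+\frac{\pi^2}3\chi\rho^3\big(Q_\alpha\,\rho*\eta_\epsilon-1\big)\,dx\,dt=0 .
\]
Let $\epsilon\to0$. The term containing $R_\epsilon$ disappears by \eqref{commutator.eq}. Since $Q_\alpha\ge0$, Fatou's lemma applies to the term containing $\rho*\eta_\epsilon$. Changing variables to $\alpha=\Lambda(t,x)$ and writing $r=\rho(t,q)$, we obtain
\[
\iint\chi'\dot q\,(q-Q)+\chi\dot q\,(\dot q-\dot Q)+\frac{\pi^2}3\chi\,(r^3Q_\alpha-r^2)\,d\alpha\,dt\le0 .
\]

By the inequality of arithmetic and geometric means, $r^3Q_\alpha-r^2\ge\frac12(r^2-Q_\alpha^{-2})$. Also $\partial_\alpha\tilde q\ge1/\tilde r$ as measures, so by Jensen's inequality $Q_\alpha^{-2}$ is at most the mollification of $\tilde r^2$. Note that $\int_0^1\tilde r^2\,d\alpha=\int\tilde\rho^3\,dx$. Removing the mollification now gives
\[
\iint\chi'\dot q\,(q-\tilde q)+\chi\dot q\,(\dot q-\dot{\tilde q})+\frac{\pi^2}6\chi\,(r^2-\tilde r^2)\,d\alpha\,dt\le0 .
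\]
We add to this the inequality with the two solutions interchanged. The last terms cancel, and what remains is the assertion.
\end{proof}

For a measure $\mu$ on the circle, let $V(\mu)$ be the variance of $q(\alpha)-2\pi\alpha$ over a period. It does not depend on the choice of $q$, and it is continuous in $\mu$. Comparing with the constant solution $\tilde\rho=1/2\pi$, $\tilde u=\theta$, we see that $V(\mu_t)$ is convex along every sweep. We call a local solution \textbf{balanced} if $V(\mu_t)$ is affine along every sweep of nonseparating loops.

Every solution is balanced. Indeed, a nonseparating simple loop is part of an admissible graph with only one face. By (A), the measure $\mu_t$ is then independent of $t$.

\begin{lemma}\label{haar.lem}
For a balanced local solution, every nonseparating simple loop has uniform spectral measure and satisfies $\Phi_L=\Phi_R=\theta$.
\end{lemma}

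\begin{proof}
Include the loop in a sweep. Proposition \ref{convex.prop} gives $\dot q=\theta$, that is, $\rho u=\theta\rho$. The two equations in \eqref{euler.eq} then imply $\partial_x\rho^3=0$. By continuity of the Fourier coefficients, $\rho=1/2\pi$ and $u=\theta$ for every $t$. Finally, $h=0$ by \eqref{H.eq}.
\end{proof}

\section{Uniqueness for the Makeenko--Migdal equation}\label{unique.sec}

The uniqueness assertion in Theorem \ref{main.thm} is a special case of the following result.

\begin{theorem}[Uniqueness of Local Solutions]\label{unique.thm}
Let $\Sigma$ be as in Theorem \ref{main.thm}. Two balanced local solutions $W$ and $\tilde W$ with the same flux and the same boundary data are equal.
\end{theorem}

We will use the standard lasso basis of a connected planar graph; see \cite{LevyMaster}. Join one corner of each bounded face to a fixed vertex, by noncrossing paths that follow a spanning tree. A \textbf{lasso} follows one of these paths, goes around the face, and comes back. Every loop at the vertex is a word in the lassos. After a thin perturbation, the lassos are simple loops that meet only at the vertex.

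\subsection{The case of genus zero}

\begin{proof}[Proof of Theorem \ref{unique.thm} for the sphere, the disk, and the plane]
Let $T\le\infty$ be the area of $\Sigma$. Choose a sweep $a_t$, $0<t<T$, in which $a_t$ positively bounds a disk of area $t$, and define $d(t)$ as in Proposition \ref{convex.prop}. For both solutions, $\mu_t$ tends to the point mass at the identity as $t\to0$, and the quantile functions have the same mean $\theta t$. Hence $d(t)\to0$ as $t\to0$.

If $T<\infty$, then $d(t)\to0$ also as $t\to T$, because $\mu_t$ tends to the point mass on the sphere and to the prescribed boundary measure on the disk. If $T=\infty$, then $d$ is bounded, because both quantile functions stay within $2\pi$ of their common mean on $[0,1]$. In each case, convexity forces $d=0$. By Lemma \ref{petal.lem}, $W$ and $\tilde W$ agree on all powers of all simple loops.

The passage to general loops is the argument of \cite{DN,Hall}, which we include for completeness. By thin perturbation, it suffices to treat a loop $L$ whose only self-intersections are simple crossings, and we use induction on their number. Choose a disk $U$ containing $L$, and join $L$ to $\partial U$ by an edge. By \eqref{local.eq} and the inductive hypothesis, $W(L)-\tilde W(L)$ does not change when the area vector moves in the span of the $\nu_v$.

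Let $n(F)$ be the winding number of $L$ around a face $F$, with $n=0$ on the outer face. A function on the faces that is orthogonal to every $\nu_v$ has the same jump across every edge of $L$, and so is a linear combination of $1$ and $n$. Thus, the allowed motions include all those that preserve the total area and the signed area $\sigma=\sum_Fn(F)|F|$.

Suppose $\sigma>0$, and let $F$ have maximal winding number. We move the area vector along a segment toward the vector that gives area $\sigma/n(F)$ to $F$ and all the remaining area to the outer face. If $\sigma<0$, we do the same with a face of minimal winding number, and if $\sigma=0$, we move all the area to the outer face. All lassos except that of $F$ tend to $1$ in $L^2$. The loop thus becomes arbitrarily close to a power of a simple loop, on which $W$ and $\tilde W$ agree.
\end{proof}

\subsection{The case of positive genus}

Here a nonseparating curve takes over the role of the unbounded face.

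\begin{proof}[Proof of Theorem \ref{unique.thm} in genus $g\ge1$]
Cut $\Sigma$ along disjoint nonseparating simple loops $a_1,\dots,a_g$ to obtain a connected planar surface $\Sigma'$. We regard one copy of $a_1$ as the outer boundary of $\Sigma'$, and the other boundary components as holes.

We first show that $W$ is determined on loops in the interior of $\Sigma'$. By a \textbf{bouquet}, we mean a family of simple loops in $\Sigma'$, meeting only at a point $v$, that positively bound disjoint regions. Each region is a disk or a collar of a hole, and each hole has a collar. Given a loop in $\Sigma'$, we put it in a connected graph that cuts off a thin collar from each hole, and we pass to the lasso basis. The loop is then a limit of a fixed word in bouquets whose collars have areas tending to zero.

Let $\kappa$ be a corner of a bouquet in its outer face. Draw a simple loop $a$ that leaves and returns in $\kappa$ and has the entire bouquet on its left. It is parallel to the outer boundary, so it is nonseparating in $\Sigma$. By Lemma \ref{haar.lem} and \eqref{oneside.eq}, the drift of the bouquet at $\kappa$ is a scalar:
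\begin{equation}\label{outer.eq}
K_\kappa=i\theta-\tfrac12 .
\end{equation}

Now let $c$ be a member of the bouquet. We go from the outer corner before $c$ to the outer corner after $c$, applying \eqref{SD.eq} to the two ends of $c$. By \eqref{outer.eq}, the left sides add up to zero. Thus, for every reduced word $w$ in the bouquet,
\[
\sum_{w=w_1c^nw_2}\big[\tau(w_1)\tau(c^nw_2)-\tau(w_1c^n)\tau(w_2)\big]=0,
\]
where the sum is over the maximal blocks $c^n$ in $w$. (This is the vanishing of the liberation gradient, which characterizes freeness \cite{Voi6}.) If $w$ begins with a power of $c$ and ends with a different letter, the identity expresses $\tau(w)$ in terms of shorter words. Up to conjugacy, every word is of this form for some $c$ or is a power of a single letter. The distribution of the bouquet is therefore a fixed continuous function of the distributions of its members.

A member surrounding a copy of some $a_i$ is nonseparating, so its distribution is uniform. A member surrounding $\partial_j$ has a distribution that tends, as the collar shrinks, to the one prescribed by $\mu_j$. Finally, consider a member bounding a disk, and shrink it through a sweep of smaller disks. By \eqref{outer.eq}, $\Phi_R=\theta$ along this sweep. The computation in Proposition \ref{euler.prop} shows that the moments $m_n$ along the sweep satisfy
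\[
\dot m_n=n\big(i\theta-\tfrac12\big)m_n-\frac n2\sum_{k=1}^{n-1}m_km_{n-k},\qquad m_n(0)=1 .
\]
This triangular system has a unique solution, the moments of a rotated free unitary Brownian motion \cite{Biane}. Hence $W=\tilde W$ on loops in $\Sigma'$.

For a general loop $L$, take a graph containing $L$ and all the $a_i$. We use induction on the number of steps that $L$ makes along edges not in any $a_i$. Suppose that whenever $L$ arrives at one of the $a_i$, it next leaves on the same side. Then $L$ is a thin perturbation of a loop in $\Sigma'$, and we are done.

Otherwise, $L$ is conjugate to a product $x_1\cdots x_k$ of excursions from some $a=a_i$, with $\varepsilon_0=\pm1$ in the notation of Proposition \ref{markov.prop}. Then \eqref{markov.eq} expresses $E_a(x_1\cdots x_k)$ in terms of $E_a(x_1\cdots x_j)$ and $E_a(x_{j+1}\cdots x_k)$, with $0<j<k$. Since $a$ is uniformly distributed, the Fourier coefficients of these functions are the values of $W$ on the loops $a^nx_1\cdots x_j$ and $a^nx_{j+1}\cdots x_k$. The inductive hypothesis applies to these loops, and so $W(L)=\tilde W(L)$.
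\end{proof}

\section{The large-$N$ limit}\label{limit.sec}

Let $\Sigma$ be compact, of area $T$, and let $p_t$ be the heat kernel on $SU(N)$ with generator $\frac12\Delta$. On an admissible graph, the Yang--Mills measure has density proportional to $\prod_Fp_{|F|}(\hol(\partial F))$. The reference measure makes the edge variables Haar distributed, subject to each boundary holonomy being uniform in its prescribed class \cite{Sen1,Sen2}. These measures are consistent under refinement \cite{LevyMarkov}. They define a random function $W_N(L)=\tr(\hol(L))$ satisfying (P), whose law is invariant under isotopies that preserve the face areas.

We use the abstract Makeenko--Migdal equation of \cite[Theorem 2 and Section 3.3]{DGHK}, which reads as follows. Let $g_1,\dots,g_4$ be the variables of four distinct outgoing edges at an interior vertex of valence four, in cyclic order, with the face of area $t_1$ between the first two. Let $f$ be a smooth function of the edge variables that is invariant under $(g_1,g_3)\mapsto(g_1x,g_3x)$ and under $(g_2,g_4)\mapsto(g_2x,g_4x)$. Then, with or without constraints,
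\begin{equation}\label{abstract.eq}
\left(\frac{\partial}{\partial t_1}-\frac{\partial}{\partial t_2}+\frac{\partial}{\partial t_3}-\frac{\partial}{\partial t_4}\right)\E\{f\}=-\E\{\nabla^{g_1}\cdot\nabla^{g_2}f\},
\end{equation}
where the gradients are left-invariant. For an orthonormal basis $\{X\}$ of $\mathfrak{su}(N)$, we have
\begin{align}
\sum_X\tr(XAXB)&=-\tr(A)\tr(B)+N^{-2}\tr(AB),\label{split.eq}\\
\sum_X\tr(XA)\tr(XB)&=-N^{-2}\big(\tr(AB)-\tr(A)\tr(B)\big).\label{merge.eq}
\end{align}

\subsection{Two estimates}

\begin{lemma}\label{small.lem}
Let $L$ be a simple loop bounding a disk of area $s\le T/2$. Then $\E\{1-\re W_N(L)\}\le Cs$, and
\[
|W_N(L)-1|\le Cs+o(1),\qquad|\im W_N(L)|\le Cs^{3/2}+o(1).
\]
Here $C$ depends only on $T$, and $o(1)$ tends to zero in probability as $N\to\infty$.
\end{lemma}

\begin{proof}
The group $SU(N)$ has nonnegative Ricci curvature, dimension less than $N^2$, and diameter at most $2\pi N$. On such a manifold, a positive solution of the heat equation satisfies the Harnack inequality of Li and Yau \cite{LY},
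\[
f(t,x)\le f(t',x')\,(t'/t)^{\dim/2}\exp\big(\mathrm{dist}(x,x')^2/2(t'-t)\big),\qquad 0<t<t'.
\]
If $f\le A$, it also satisfies Hamilton's estimate \cite{Ham}, $t|\nabla\log f|^2\le2\log(A/f)$. Since $p_t$ has mean one, the first inequality gives $e^{-CN^2}\le p_t\le e^{CN^2}$ for $T/4\le t\le T$. The second then gives $|\nabla\log p_t|\le CN$ for $T/2\le t\le T$.

Include $L$ in a sweep of disks, and let $y_s$ be the holonomy around the disk of area $s$. Integrating out the complement of the disk shows that $y_s$ is Brownian motion on $SU(N)$, Doob-transformed by a function $Z_{T-s}$. Here $Z_t$ is the convolution of $p_t$ with a probability measure that does not depend on $t$. The drift $\nabla\log Z_{T-s}$ therefore has length at most $CN$ for $s\le T/2$. Writing it as $y_sB_s$, we have $\tr(B_s)=0$ and $\tr(B_s^*B_s)\le C^2$.

By It\^o's formula,
\[
d\,\tr(y_s)=-\tfrac12(1-N^{-2})\tr(y_s)\,ds+\tr\big((y_s-1)B_s\big)\,ds+dM_s,
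\]
where $M$ is a martingale with quadratic variation $O(N^{-2})$. The drift terms are bounded, which gives the first two claims. The second drift term is at most $C(2-2\re\tr(y_s))^{1/2}$ in absolute value, which gives the third.
\end{proof}

In particular, thin perturbations change $W_N$ by an amount that is small in mean square, uniformly in $N$.

\begin{lemma}\label{spectator.lem}
In the situation of Definition \ref{local.def}, let $R_N$ be the difference of the two sides of \eqref{local.eq}, evaluated for $W_N$. Then $\E\{|R_N|^2\}\to0$.
\end{lemma}

\begin{proof}
The conjugate of $R_N$ is an integral of products of Wilson loops. By bounded convergence, it suffices to show that $\E\{R_N\Psi\}\to0$ for each such product $\Psi$. Trace out the loops of $\Psi$ in an admissible graph $\G'$ that crosses $\partial U$. After a thin perturbation of $\G'$, we may assume that $\G^r$ and $\G'$ are transverse for all but finitely many $r$. The function $\Gamma(r)=\E\{W_N(L^r)\Psi\}$ is continuous, and between the exceptional values of $r$ it is a smooth function of the face areas of $\G^r\cup\G'$.

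The graph $\G'$ cuts each edge $e$ of $\G^r$ into pieces. For a piece $e'$, let $k(e')$ be the derivative of $\Gamma$ with respect to the area on the left of $e'$, minus the derivative with respect to the area on the right. Then $\Gamma'(r)$ is the sum over pieces of $k(e')$ times the rate at which $e'$ sweeps area to its right.

Apply \eqref{abstract.eq} to $f=W_N(L^r)\Psi$ at a crossing of $\G^r$ with $\G'$. One gradient acts on $W_N(L^r)$ and the other acts on $\Psi$, so the right side is $O(N^{-2})$ by \eqref{merge.eq}. Thus, up to $O(N^{-2})$, all the pieces of $e$ have a common value $k(e)$.

At a vertex of $\G^r$, the values of $k$ on the outgoing pieces add up to zero. Since $U$ is a disk, there is consequently a function $\phi$ on the faces of $\G^r$ in $U$ such that
\[
k(e)=\phi(\text{left face})-\phi(\text{right face})+O(N^{-2})
\]
for all edges inside $U$. It follows that
\[
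\Gamma'(r)=\sum_F\phi(F)\frac{d|F|}{dr}+O(N^{-2})=\sum_v\lambda_v\langle\phi,\nu_v\rangle+O(N^{-2}).
\]
Up to $O(N^{-2})$, the number $\langle\phi,\nu_v\rangle$ is the left side of \eqref{abstract.eq} at $v$. There both gradients act on $W_N(L^r)$, and \eqref{split.eq} gives $\E\{W_N(L^r_{v,1})W_N(L^r_{v,2})\Psi\}+O(N^{-2})$. Integrating in $r$ completes the proof.
\end{proof}

\subsection{Convergence and existence}

\begin{proof}[Proof of Theorem \ref{limit.thm}]
The functions satisfying (P) form a compact space under pointwise convergence, and the law of $W_N$ defines a Radon probability measure on it. Let $\mathbb P$ be any weak cluster point of these measures. Every $W$ in the support of $\mathbb P$ has boundary data $(\mu_j)$. By Lemma \ref{small.lem}, it also satisfies $\omega(s)\le C\sqrt s$, and $|\im W(L)|\le Cs^{3/2}$ for simple loops bounding a disk of small area $s$.

The Riemann sums for the integral in \eqref{local.eq} converge uniformly on the support of $\mathbb P$. For $W_N$, they converge in mean square, uniformly in $N$. By Lemma \ref{spectator.lem}, the difference of the two sides of \eqref{local.eq} is thus a continuous function on the support with mean square zero, and so it vanishes there. Every $W$ in the support is therefore a local solution with flux zero.

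Along a sweep of nonseparating loops, the law of the spectral measure of $\hol(a_t)$ does not depend on $t$. The quantity $V(\mu_{t-s})-2V(\mu_t)+V(\mu_{t+s})$ thus has mean zero under $\mathbb P$. It is continuous in $W$ and nonnegative on the support, so it vanishes there. Hence every $W$ in the support is balanced.

By Theorem \ref{unique.thm}, the support is a single point $W$, which does not depend on $\mathbb P$. Thus $W_N(L)\to W(L)$ in probability for every $L$. The limit satisfies (A) because $\E\{W_N\}$ does. It satisfies (MM) because we may pass to the limit in the integrated form of \eqref{abstract.eq}, with $f=W_N(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
Only existence remains to be shown. Every probability measure on the circle is a limit of eigenvalue distributions of matrices in $SU(N)$. Theorem \ref{limit.thm} therefore gives a solution $W$ with flux zero for any boundary data. In the plane, we take the master field of \cite{LevyMaster}.

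Suppose $\Sigma$ is the plane or has nonempty boundary. Choose a one-form $\eta$ whose differential is the area form, and put
\[
W^\theta(L)=\exp\Big(i\theta\oint_L\eta\Big)W(L).
\]
This function satisfies (P) and (C). If $L$ is homologous to a combination of boundary components, then $\oint_L\eta$ is an affine function of the face areas whose derivative along each $\nu_v$ is zero. Otherwise, $L$ has nonzero intersection number with some nonseparating simple loop. Twisting the edge variables across that loop by $e^{2\pi i/N}$ preserves the Yang--Mills measure, so $\E\{W_N(L)\}=0$ for large $N$, and $W(L)=0$. It follows that $W^\theta$ satisfies (A) and (MM). It has flux $\theta$, and its boundary data are fixed rotations of those of $W$, so they can be prescribed at will.

If $\Sigma$ is closed, we identify the complement of a point $p$ with the interior of a surface that has the same area and one boundary component. On that surface, take the solution with flux $\theta$ and trivial boundary holonomy. Small loops around $p$ tend to $1$ in $L^2$, so moving an edge across $p$ is a thin perturbation. The solution therefore extends to a solution on $\Sigma$.

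Finally, a real solution has flux zero. Conversely, when there is no boundary, the solution with flux zero is real, because its complex conjugate is also a solution with flux zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} P. D. Anderson and M. Kruczenski, Loop equations and bootstrap methods in the lattice, Nucl. Phys. B \textbf{921} (2017).

\bibitem{Biane} P. Biane, Free Brownian motion, free stochastic calculus and random matrices, Fields Inst. Commun. \textbf{12} (1997).

\bibitem{Chatterjee} S. Chatterjee, Rigorous solution of strongly coupled $SO(N)$ lattice gauge theory in the large $N$ limit, Comm. Math. Phys. \textbf{366} (2019).

\bibitem{Dab} Y. Dabrowski, A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption, J. Funct. Anal. \textbf{258} (2010).

\bibitem{Dahl} A. Dahlqvist, Large $N$ limit of Wilson loops on orientable closed surfaces in the light of Koike--Schur--Weyl duality and spin networks, arXiv:2603.11374.

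\bibitem{DL1} A. Dahlqvist and T. Lemoine, Large $N$ limit of Yang--Mills partition function and Wilson loops on compact surfaces, arXiv:2201.05882.

\bibitem{DL2} A. Dahlqvist and T. Lemoine, Large $N$ limit of the Yang--Mills measure on compact surfaces II: Makeenko--Migdal equations and planar master field, arXiv:2201.05886.

\bibitem{DN} A. Dahlqvist and J. Norris, Yang--Mills measure and the master field on the sphere, Comm. Math. Phys. \textbf{377} (2020).

\bibitem{DiPL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. \textbf{98} (1989).

\bibitem{DGHK} B. K. Driver, F. Gabriel, B. C. Hall, and T. Kemp, The Makeenko--Migdal equation for Yang--Mills theory on compact surfaces, Comm. Math. Phys. \textbf{352} (2017).

\bibitem{Gui} A. Guionnet, First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models, Comm. Math. Phys. \textbf{244} (2004).

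\bibitem{Hall} B. C. Hall, The large-$N$ limit for two-dimensional Yang--Mills theory, Comm. Math. Phys. \textbf{363} (2018).

\bibitem{Ham} R. S. Hamilton, A matrix Harnack estimate for the heat equation, Comm. Anal. Geom. \textbf{1} (1993).

\bibitem{KK} V. A. Kazakov and I. K. Kostov, Non-linear strings in two-dimensional $U(\infty)$ gauge theory, Nucl. Phys. B \textbf{176} (1980).

\bibitem{KZ} V. Kazakov and Z. Zheng, Bootstrap for lattice Yang--Mills theory, Phys. Rev. D \textbf{107} (2023).

\bibitem{LevyMarkov} T. L\'evy, Two-dimensional Markovian holonomy fields, Ast\'erisque \textbf{329} (2010).

\bibitem{LevyMaster} T. L\'evy, The master field on the plane, Ast\'erisque \textbf{388} (2017).

\bibitem{LY} P. Li and S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. \textbf{156} (1986).

\bibitem{Magee} M. Magee, Random unitary representations of surface groups II: The large $n$ limit, Geom. Topol. \textbf{29} (2025).

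\bibitem{MM} Yu. M. Makeenko and A. A. Migdal, Exact equation for the loop average in multicolor QCD, Phys. Lett. B \textbf{88} (1979).

\bibitem{Mat} A. Matytsin, On the large-$N$ limit of the Itzykson--Zuber integral, Nucl. Phys. B \textbf{411} (1994).

\bibitem{McCann} R. J. McCann, A convexity principle for interacting gases, Adv. Math. \textbf{128} (1997).

\bibitem{Sen1} A. Sengupta, Gauge theory on compact surfaces, Mem. Amer. Math. Soc. \textbf{126} (1997).

\bibitem{Sen2} A. Sengupta, Yang--Mills on surfaces with boundary: quantum theory and symplectic limit, Comm. Math. Phys. \textbf{183} (1997).

\bibitem{Singer} I. M. Singer, On the master field in two dimensions, in \textit{Functional Analysis on the Eve of the 21st Century}, Vol. 1, Birkh\"auser (1995).

\bibitem{Voi5} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory V, Invent. Math. \textbf{132} (1998).

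\bibitem{Voi6} D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory VI, Adv. Math. \textbf{146} (1999).

\end{thebibliography}

\end{document}
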